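\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\newenvironment{remarks}{\begin{trivlist}\item {\bf
        Remarks.\,}}{\mbox{}\hfill$\square$\end{trivlist}}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\Gr}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\Gd}{\check G}
\newcommand{\Bd}{\check B}
\newcommand{\Nd}{\check N}
\newcommand{\Td}{\check T}
\newcommand{\Sp}[1]{\overline{S_{#1}}}
\newcommand{\Sm}[1]{\overline{S^-_{#1}}}
\newcommand{\BM}{H^{\mathrm{BM}}}
\DeclareMathOperator{\Hom}{Hom}
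\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[MV-cycles and the Hopf algebra of the dual group]
{Mirkovi\'c-Vilonen cycles and the Hopf algebra of the dual group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent For a complex reductive group $G$, we realize the integral
coordinate ring of the Langlands dual group as a Hopf algebra of algebraic
cycles. The cycles lie in the product of $G(\OO)$ with the loop
Grassmannian and are indexed by pairs of Mirkovi\'c-Vilonen cycles. The
product and the coproduct are both limits of families of varieties. This
gives, in every type, a basis of the coordinate ring in which the product,
the coproduct and the counit have nonnegative integer coefficients. The
basis extends the Mirkovi\'c-Vilonen basis from the unipotent subgroup to
the whole group, and it is nonnegative on the totally nonnegative semigroup.

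\vspace{3mm}
\noindent (Mathematics subject classification numbers: 14L35, 20G05, 22E57)
\end{abstract}

\maketitle

\section{Introduction}

Fix a connected complex reductive group $G$, and put $\OO=\CC[[t]]$ and
$\KK=\CC((t))$. The geometric Satake equivalence~\cite{MV} recovers the
Langlands dual group $\Gd$, a split reductive group over $\ZZ$, from the
loop Grassmannian $\Gr=G(\KK)/G(\OO)$. It does so indirectly, as the
automorphism group of a fiber functor on a category of perverse sheaves.

Part of $\Gd$ can be seen directly. Let $N$ and $N^-$ be opposite maximal
unipotent subgroups of $G$, normalized by a maximal torus $T$. A coweight
$\mu$ gives a point $\underline\mu\in\Gr$ and two orbits
$S_\mu=N(\KK)\underline\mu$ and $S^-_\mu=N^-(\KK)\underline\mu$. The
components of the closure of $S_\mu\cap S^-_\nu$ are the \emph{MV-cycles}
with highest coweight $\mu$ and lowest coweight~$\nu$. Anderson~\cite{A}
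conjectured that MV-cycles, taken up to shifts, span a Hopf algebra
isomorphic to the ring of functions on a maximal unipotent subgroup
$\Nd\subset\Gd$. This was one of the motivations for the description of
MV-cycles in type A by Anderson and Kogan~\cite{AK1}. Both operations are
now understood. The product is fusion, as shown in~\cite{AK2} for type A
and by Baumann, Kamnitzer and Knutson~\cite{BKK} in general. The coproduct,
in dual form, was constructed by Schieder~\cite{S} and identified by
Finkelberg, Krylov and Mirkovi\'c~\cite{FKM}.

Our aim is to do the same for the whole group $\Gd$. MV-cycles alone cannot
suffice. The intersection $S_\mu\cap S^-_\nu$ is empty unless $\mu\geq\nu$,
so it can account only for matrix entries on or above the diagonal. We
therefore move one of the two orbits by an element $g\in G(\OO)$, and keep
$g$ as a variable:
\[
\{(g,x)\in G(\OO)\times\Gr \mid x\in S^-_\nu,\ gx\in S_\mu\}.
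\]
We call the components of this space \emph{matrix cycles}. Those that
dominate $G(\OO)$ correspond to MV-cycles. The others lie over the
complement of the big cell, and they supply the missing functions.

Theorem~\ref{thm:main} says that the free abelian group on matrix cycles,
with a product and a coproduct defined by two explicit degenerations, is
the Hopf algebra $\ZZ[\Gd]$. Its structure constants are multiplicities of
components in limits of varieties, so they are nonnegative integers.
Theorem~\ref{thm:positive} shows that this basis restricts to the MV basis
on a Borel subgroup and is nonnegative on Lusztig's totally nonnegative
semigroup~\cite{L2}. Theorem~\ref{thm:reps} gives a positive formula for
the action of $\Gd$ on the MV basis of any tensor product of irreducible
representations.

There are two reasons for wanting such a basis. First, it presents $\Gd$,
with its group law, by intersection multiplicities alone. Second,
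simultaneous positivity of product and coproduct is a strong property. For
the canonical basis of the modified quantum group it is Lusztig's
conjecture~\cite[25.4.2]{L1}, which is stated for symmetric Cartan data;
see~\cite{FH} for recent progress. Our basis has no quantum parameter, but
its positivity holds in all types.

Several of the ideas come from earlier work. Essentially the same varieties
underlie the projective objects of~\cite[\S\S9--10]{MV}, and related cycles
attached to configurations of flags appear in the work of Goncharov and
Shen~\cite{GS}. Our coproduct degenerates a diagonal along a one-parameter
subgroup. This device is used by Brion~\cite{Br} and by Drinfeld and
Gaitsgory~\cite{DG}, and it is how \cite{S,FKM} treat $\Nd$. What is new
here is the Hopf algebra for the whole group, its identification over
$\ZZ$, and the resulting positivity. We use the geometric Satake
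equivalence and do not reprove it. We also do not give a combinatorial rule
for the multiplicities.

Section~\ref{sec:results} contains the definitions and the main results.
In Section~\ref{sec:degenerations} we check that the two limits are sums of
matrix cycles. Section~\ref{sec:coefficients} attaches a cycle to each
matrix coefficient of $\Gd$, and Section~\ref{sec:operations} shows that
this respects both operations. In Section~\ref{sec:bigcell} we project the
cycles to $G(\OO)$ to find the counit and the Chevalley generators, and we
finish the proofs.

\section{Main results}\label{sec:results}

\subsection{Matrix cycles}

For a coweight $\mu$ put $|\mu|=\langle2\rho,\mu\rangle$, where $2\rho$ is
the sum of the positive roots. An element $\beta$ of the coroot lattice has
height $\hgt\beta=|\beta|/2$. For dominant $\lambda$, the orbit
$\Gr_\lambda=G(\OO)\underline\lambda$ is smooth of dimension $|\lambda|$.
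Let $V(\lambda)$ be the irreducible representation of $\Gd_\QQ$ with
highest weight $\lambda$. We use the following facts from~\cite{MV,A,K}.

We have $\Sp\mu=\bigcup_{\gamma\leq\mu}S_\gamma$ and
$\Sm\nu=\bigcup_{\gamma\geq\nu}S^-_\gamma$. The intersection
$S_\mu\cap S^-_\nu$ is empty unless $\mu\geq\nu$, and is the point
$\underline\nu$ if $\mu=\nu$. It has pure dimension $\hgt(\mu-\nu)$, and
its components are counted by the Kostant partitions of $\mu-\nu$. The
intersections with $\Gr_\lambda$ have pure dimensions
\begin{equation}\label{eq:dim}
\dim(\Gr_\lambda\cap S_\mu)=\tfrac12(|\lambda|+|\mu|),\qquad
\dim(\Gr_\lambda\cap S^-_\mu)=\tfrac12(|\lambda|-|\mu|),
\end{equation}
and each of the two has $\dim V(\lambda)_\mu$ components.

To stay in finite dimensions, let $Z\subset\Gr$ be a closed union of
finitely many orbits $\Gr_\lambda$. Let $K=G(\OO/t^m)$, with $m$ so large
that $K$ acts on $Z$. Put
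\[
\cX_{\mu\nu}=\{(g,x)\in K\times Z\mid x\in\Sm\nu,\ gx\in\Sp\mu\}.
\]
Suppose $\Gr_\lambda\subseteq Z$. For a component $Y$ of
$\Gr_\lambda\cap S_\mu$ and a component $X$ of $\Gr_\lambda\cap S^-_\nu$,
set
\[
C_{Y,X}=\overline{\{(g,x)\in K\times Z\mid x\in X,\ gx\in Y\}}.
\]
We call this a \emph{matrix cycle} of type $\lambda$ and weight
$(\mu,\nu)$. By Lemma~\ref{lem:components}, the matrix cycles are the
components of $\cX_{\mu\nu}$ of dimension $\dim K+\hgt(\mu-\nu)$, which is
the largest possible.

Enlarging $Z$ does not change a matrix cycle, and enlarging $m$ replaces it
by its preimage. We identify cycles related in this way. Let $\cA_{\mu\nu}$
be the free abelian group on the matrix cycles of weight $(\mu,\nu)$ and of
all types, and let $\cA=\bigoplus\cA_{\mu\nu}$.

\subsection{Product and coproduct}\label{sec:definitions}

Consider a variety over the line $\CC$, and in it an irreducible family of
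closed subvarieties $W^s$, $s\in\CC^*$. We write $\lim_{s\to0}W^s$ for the
divisor of the function $s$ on the closure of the family. This is an
effective cycle of dimension $\dim W^s$ in the fiber over $0$.

For the product we use the Beilinson-Drinfeld Grassmannian over $\CC$. Its
fiber over $s$ parametrizes $G$-bundles on the $t$-line trivialized away
from $t=0$ and $t=s$. Using the local coordinates $t$ and $t-s$, this fiber
is $\Gr\times\Gr$ for $s\neq0$ and $\Gr$ for $s=0$. Let
$C_1\subseteq K\times Z_1$ and $C_2\subseteq K\times Z_2$ be matrix cycles,
and let $\tilde Z$ be the closure of $Z_1\times Z_2\times\CC^*$. It is
projective over $\CC$. For large $m$ it carries an action of the smooth
group scheme $\tilde K$ over $\CC$ with fibers
\[
\tilde K_s=G\big(\CC[t]/(t^m(t-s)^m)\big).
\]
Here $\tilde K_s=K\times K$ for $s\neq0$, and $\tilde K_0=G(\OO/t^{2m})$.
Thus $C_1\times C_2$ lies in each nonzero fiber of
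$\tilde K\times_\CC\tilde Z$, and we define
\begin{equation}\label{eq:product}
C_1\cdot C_2=\lim_{s\to0}\,(C_1\times C_2).
\end{equation}

For the coproduct fix a strictly dominant coweight $\eta$, and write
$\tau^\eta\in T$ for its value at $\tau\in\CC^*$. For a matrix cycle
$C\subseteq K\times Z$ define
\begin{equation}\label{eq:coproduct}
\Delta(C)=\lim_{\tau\to0}\big\{\big((h,y),(g,x)\big)\in(K\times Z)^2\ \big|\
y=\tau^\eta gx,\ (h\tau^\eta g,x)\in C\big\}.
\end{equation}
A component $C'\times C''$ of this limit is read as $C'\otimes C''$. Limits
commute with smooth pullback, so neither definition depends on $m$.

Finally, let $\theta$ be a Chevalley involution of $G$, inverting $T$. The
map $(g,x)\mapsto(\theta(g)^{-1},\theta(gx))$ takes a matrix cycle $C$ of
weight $(\mu,\nu)$ to a matrix cycle $C^*$ of weight $(-\nu,-\mu)$.

\begin{theorem}\label{thm:main}
The operations \eqref{eq:product} and \eqref{eq:coproduct} make $\cA$ a
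Hopf algebra, canonically isomorphic to $\ZZ[\Gd]$. Hence the matrix cycles
form a basis of $\ZZ[\Gd]$ in which the product and the coproduct have
nonnegative integer coefficients.

The counit equals $1$ on exactly one matrix cycle of each weight
$(\nu,\nu)$, and vanishes on all other matrix cycles. The antipode sends a
matrix cycle $C$ of weight $(\mu,\nu)$ to $(-1)^{\hgt(\mu-\nu)}C^*$.
\end{theorem}

For example, let $G=GL_n$ and $Z=\Gr_{(1,0,\dots,0)}=\mathbb P^{n-1}$.
Number the $T$-fixed points of $Z$ from the highest to the lowest, and let
$P_{[i..j]}$ be the linear span of those numbered $i,\dots,j$. There are
$n^2$ matrix cycles in $K\times Z$, namely
\[
C_{ij}=\{(g,x)\mid x\in P_{[1..j]},\ gx\in P_{[i..n]}\}.
\]
The graph $\{(\tau^\eta x,x)\}$ degenerates to
$\sum_kP_{[1..k]}\times P_{[k..n]}$, so \eqref{eq:coproduct} gives
$\Delta(C_{ij})=\sum_kC_{ik}\otimes C_{kj}$. This is the rule for
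multiplying matrices.

\begin{remarks}
\noindent(1) Let $\Td\subset\Gd$ be the torus dual to $T$. The isomorphism
identifies $\cA_{\mu\nu}$ with the functions satisfying
$f(hzh')=\mu(h)f(z)\nu(h')$ for $h,h'\in\Td$. It also respects the
Peter-Weyl filtration; see Proposition~\ref{prop:iso}.

\smallskip
\noindent(2) The isomorphism does not involve $\eta$. So the multiplicities
in \eqref{eq:coproduct} do not depend on $\eta$.

\smallskip
\noindent(3) The closures of $X$ and $Y$ are MV-cycles. The basis is
therefore indexed by $\lambda$ and two MV-polytopes in the convex hull of
the Weyl orbit of $\lambda$, one containing its highest vertex and the
other its lowest~\cite{A,K}. In type A these polytopes are described
in~\cite{AK1}.
\end{remarks}

\subsection{Positivity}

We now regard matrix cycles as functions on $\Gd$. Let $\Bd=\Td\Nd$ be the
Borel subgroup whose roots are the positive coroots of $G$. The MV basis of
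$V(\lambda)$ consists of vectors $[X]$, one for each component $X$ of each
$\Gr_\lambda\cap S^-_\nu$. Let $v_\lambda^*$ be the coordinate of the
highest basis vector $v_\lambda$. The functions
$n\mapsto\langle v_\lambda^*,n[X]\rangle$ form the MV basis of
$\CC[\Nd]$~\cite{BKK}; the one attached to an MV-cycle $M=\overline X$, or
to any shift of it, is denoted $b_M$.

\begin{theorem}\label{thm:positive}
\textup{(i)} The matrix cycles that do not dominate $K$ form a basis of the
ideal of $\Bd$. The others are in bijection with MV-cycles, and the one
corresponding to $M$ restricts to $b_M$ on $\Nd$.

\textup{(ii)} There is a pinning $(x_j,y_j)$ of $\Gd$ with the following
property. Let $C$ be a matrix cycle, and let each of $z_1,\dots,z_k$ be one
of the root subgroups $x_j$ or $y_j$. Then
$C\big(z_1(a_1)\cdots z_k(a_k)\big)$ is a polynomial in $a_1,\dots,a_k$
with nonnegative integer coefficients. In particular, $C$ is nonnegative on
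the totally nonnegative semigroup $\Gd_{\geq0}$.
\end{theorem}

Given dominant coweights $\lambda_1,\dots,\lambda_n$, let $U$ be the smooth
variety of sequences $(\underline0=u_0,u_1,\dots,u_n)$ in $\Gr$ such that
$u_i$ has position $\lambda_i$ relative to $u_{i-1}$. Let $f\colon U\to\Gr$
send a sequence to $u_n$. Then $f^{-1}(S^-_\nu)$ has pure dimension
$\frac12(\dim U-|\nu|)$. Its components $X$, for all $\nu$, give the MV
basis $[X]$ of $V(\lambda_1)\otimes\dots\otimes V(\lambda_n)$; see
\cite{GS,BGL}. We replace each $X$ by its closure in $U$, take
$Z\supseteq f(U)$, and take $m$ so large that $K$ acts on $U$.

\begin{theorem}\label{thm:reps}
For every such $X$ there are integers $k_{X',C}\geq0$ such that, in
$U\times K\times Z$,
\[
\lim_{\tau\to0}\{(\tau^\eta gu,\,g,\,f(u))\mid u\in X,\ g\in K\}
=\sum_{X',C}k_{X',C}\ X'\times C .
\]
Here $X'$ runs over the MV basis and $C$ over matrix cycles. An element
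$z\in\Gd$ acts by
\[
z\,[X]=\sum_{X',C}k_{X',C}\,C(z)\,[X'].
\]
In particular, $\Gd_{\geq0}$ acts by nonnegative matrices in the MV basis.
\end{theorem}

\section{Degenerations of cycles}\label{sec:degenerations}

In this section we show, by counting dimensions, that the limits above have
the stated form.

\begin{lemma}\label{lem:components}
The variety $\cX_{\mu\nu}$ has dimension at most $\dim K+\hgt(\mu-\nu)$.
Its components of that dimension are the matrix cycles of weight
$(\mu,\nu)$ in $K\times Z$.
\end{lemma}

\begin{proof}
The map $K\times\Gr_\lambda\to\Gr_\lambda\times\Gr_\lambda$,
$(g,x)\mapsto(gx,x)$, is smooth and surjective. Its fibers are cosets of
point stabilizers, which are connected of dimension $\dim K-|\lambda|$. So
the preimage of an irreducible variety is irreducible. Now $\cX_{\mu\nu}$
is the finite union of the preimages of the sets
$(\Gr_\lambda\cap S_{\mu'})\times(\Gr_\lambda\cap S^-_{\nu'})$ with
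$\Gr_\lambda\subseteq Z$, $\mu'\leq\mu$ and $\nu'\geq\nu$.
By~\eqref{eq:dim}, such a preimage has pure dimension
$\dim K+\hgt(\mu'-\nu')$, whatever $\lambda$ is.
\end{proof}

In the Beilinson-Drinfeld Grassmannian, a limit of points of
$\Sp{\mu_1}\times\Sp{\mu_2}$ lies in $\Sp{\mu_1+\mu_2}$, and likewise for
the opposite orbits~\cite[\S6]{MV}. Suppose $C_i$ has weight
$(\mu_i,\nu_i)$. Then the limit \eqref{eq:product} is supported on
$\cX_{\mu_1+\mu_2,\nu_1+\nu_2}$ and has the dimension given in
Lemma~\ref{lem:components}. So it is a sum of matrix cycles.

For the coproduct we need to know where the graph of $\tau^\eta$ goes. Put
\[
E=\bigcup_{\underline\gamma\in Z}(Z\cap\Sm\gamma)\times(Z\cap\Sp\gamma),
\qquad
D=\{(\tau^\eta y,y,\tau)\mid y\in Z,\ \tau\neq0\}\cup(E\times\{0\}).
\]

\begin{lemma}\label{lem:graph}
The set $D$ is closed in $Z\times Z\times\CC$.
\end{lemma}

\begin{proof}
A point $y$ lies in $S_\alpha\cap S^-_\beta$ exactly when $\tau^\eta y$
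tends to $\underline\alpha$ as $\tau\to0$ and to $\underline\beta$ as
$\tau\to\infty$. In that case $\beta\leq\alpha$.

Let $(y',y,0)$ be in the closure of the graph, with $y\in S_\gamma$ and
$y'\in S^-_{\gamma'}$. We must show that $\gamma\leq\gamma'$. Choose an arc
$z(u)\in Z(\CC((u)))$ and an integer $k>0$ such that $z(u)\to y$ and
$(u^k)^\eta z(u)\to y'$ as $u\to0$. For rational $r\in[0,k]$ let $y_r\in Z$
be the limit of $(u^r)^\eta z(u)$.

Embed $Z$ equivariantly in a projective space and write $z=\sum z_j$, where
$z_j$ has weight $j$ under $\eta$. Then $y_r$ is the sum of the leading
coefficients of those $z_j$ for which $\mathrm{val}(z_j)+rj$ is least. So
$y_r$ is locally constant, and fixed by $\eta$, away from finitely many
values of $r$. Just after any value $r$ it equals
$\lim_{\tau\to0}\tau^\eta y_r$, and just before $r$ it equals
$\lim_{\tau\to\infty}\tau^\eta y_r$. These fixed points therefore increase
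with $r$. The first is $\underline\gamma$ and the last is
$\underline{\gamma'}$.
\end{proof}

We treat \eqref{eq:coproduct} and Theorem~\ref{thm:reps} together. Let $U$
be any $K$-variety, $f\colon U\to Z$ an equivariant map, and $r$ an
integer. Call $(U,f,r)$ \emph{admissible} if
$2\dim f^{-1}(\Sm\gamma)\leq r-|\gamma|$ whenever this preimage is
nonempty. The Borel-Moore homology group
\[
M_\gamma(U)=\BM_{r-|\gamma|}\big(f^{-1}(\Sm\gamma)\big)
\]
is then free on the components of dimension $\frac12(r-|\gamma|)$. For such
a component $X\in M_\nu(U)$ put
\[
\Delta_U(X)=\lim_{\tau\to0}\{(\tau^\eta gu,\,g,\,f(u))\mid u\in X,\ g\in K\},
\]
a cycle of dimension $\dim X+\dim K$ in $U\times K\times Z$.

\begin{lemma}\label{lem:coaction}
$\Delta_U(X)$ is a nonnegative combination of the basis elements of
$\bigoplus_\gamma M_\gamma(U)\otimes\cA_{\gamma\nu}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:graph}, the limit is supported on
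$\bigcup_\gamma f^{-1}(\Sm\gamma)\times\cX_{\gamma\nu}$. The term with
index $\gamma$ has dimension at most
$\frac12(r-|\gamma|)+\dim K+\frac12(|\gamma|-|\nu|)=\dim X+\dim K$. So each
component of the limit is a product of two components of the largest
allowed dimensions.
\end{proof}

In particular, take
\begin{equation}\label{eq:Umu}
U_\mu=\{(h,y)\in K\times Z\mid hy\in\Sp\mu\},\qquad f(h,y)=y,\qquad
r=2\dim K+|\mu|,
\end{equation}
with the action $g(h,y)=(hg^{-1},gy)$. Then
$f^{-1}(\Sm\gamma)=\cX_{\mu\gamma}$, so this triple is admissible, and
$\Delta_{U_\mu}$ is the coproduct \eqref{eq:coproduct}. Thus $\Delta$ maps
$\cA_{\mu\nu}$ to $\bigoplus_\gamma\cA_{\mu\gamma}\otimes\cA_{\gamma\nu}$.

\section{From matrix coefficients to cycles}\label{sec:coefficients}

\subsection{The geometric Satake equivalence}

Let $\cF$ be a $G(\OO)$-equivariant perverse sheaf on $\Gr$ with
coefficients in $\QQ$ or $\ZZ$, and let $V=H^*(\Gr,\cF)$. Over $\ZZ$ we
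assume that $V$ is free, so that the Verdier dual $\DD\cF$ is again
perverse. Its cohomology is $V^*$. We write $H^*_W$ for cohomology with
supports in $W$, and $\omega$ for a dualizing complex. We need three
results of~\cite{MV}; see also~\cite{BR}.

\begin{enumerate}
\item[(S1)] $H^k_{S^-_\nu}(\cF)$ vanishes for $k\neq|\nu|$. Hence
$H^k_{\Sm\nu}(\cF)$ vanishes for $k<|\nu|$, and
\[
V_\nu:=H^{|\nu|}_{\Sm\nu}(\cF)=H^{|\nu|}_{S^-_\nu}(\cF).
\]
Forgetting supports gives $V=\bigoplus V_\nu$. The same statements hold for
$S_\mu$, with the degree $-|\mu|$ in place of $|\nu|$
\cite[Theorems 3.5, 3.6]{MV}.

\item[(S2)] The functor $\cF\mapsto V$ is a tensor equivalence onto the
representations of $\Gd$ that are free of finite rank, and $V_\nu$ is the
weight space. The perverse $!$- and $*$-extensions $\cJ_!$ and $\cJ_*$ of
the constant sheaf on $\Gr_\lambda$ are Verdier dual. They correspond to
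the Weyl module and to the induced module. For $\cF=\cJ_*$, restriction to
$\Gr_\lambda$ identifies $V_\nu$ with the free module on the components of
$\Gr_\lambda\cap S^-_\nu$, and similarly for $S_\mu$
\cite[3.10, 8.1, 12.1, 13.1]{MV}.

\item[(S3)] Let $\cF_1,\cF_2$ be supported on $Z_1,Z_2$, with rational
coefficients. There is a complex $\cE$ on $\tilde Z$ whose restriction over
$\CC^*$ is $\cF_1\boxtimes\cF_2\boxtimes\QQ$, and such that
\[
i^*\cE=\cF_1*\cF_2,\qquad i^!\cE=(\cF_1*\cF_2)[-2]
\]
for the inclusion $i$ of the zero fiber. In particular $\cE[1]$ is an
intermediate extension. Restriction from $H^*(\tilde Z,\cE)$ to any fiber
is an isomorphism, and this is the tensor structure
$H^*(\cF_1*\cF_2)=V_1\otimes V_2$ of (S2) \cite[\S\S5--6]{MV}.
\end{enumerate}

The parity of $|\nu|$ is constant on each component of $\Gr$. On the odd
components we tacitly shift $\cF$ by one, and $\DD\cF$ oppositely. All
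classes below are then even, and no signs occur.

Put $V^*_\mu=H^{-|\mu|}_{\Sp\mu}(\DD\cF)$, so that $V^*=\bigoplus V^*_\mu$
by (S1). If $V^*_\mu$ pairs nontrivially with $V_\nu$, then $|\mu|=|\nu|$
and $\Sp\mu\cap\Sm\nu\neq\emptyset$, which forces $\mu=\nu$. So $V^*_\mu$
is the dual of $V_\mu$.

\subsection{The cycle of a matrix coefficient}

Let $\cF$ be supported on $Z$, and let $p,a\colon K\times Z\to Z$ be the
projection and the action. Since $K$ is connected, there is a unique
isomorphism $p^*\cF\cong a^*\cF$ that is the identity at $g=1$. It gives a
pairing
\begin{equation}\label{eq:pairing}
a^*\DD\cF\otimes p^*\cF\longrightarrow a^*\omega_Z
=\omega_{K\times Z}[-2\dim K].
\end{equation}
For $\xi\in V^*_\mu$ and $v\in V_\nu$, the supports of $a^*\xi$ and $p^*v$
meet in $\cX_{\mu\nu}$. So their cup product is a class
\[
c(\xi,v)=a^*\xi\cup p^*v\in\BM_{2\dim K+|\mu|-|\nu|}(\cX_{\mu\nu}).
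\]
By Lemma~\ref{lem:components}, this class is a linear combination of matrix
cycles. It does not depend on $Z$ or $m$, and it commutes with extension of
scalars from $\ZZ$ to $\QQ$. For a morphism $\phi\colon\cF\to\cF'$ we have
$c(\xi',\phi v)=c(\phi^*\xi',v)$.

Write $f_{\xi,v}(z)=\langle\xi,zv\rangle$. Since
$\QQ[\Gd]=\bigoplus V(\lambda)^*\otimes V(\lambda)$, there is a unique
linear map
\[
c\colon\QQ[\Gd]\to\cA\otimes\QQ,\qquad c(f_{\xi,v})=c(\xi,v),
\]
where $V$ is irreducible. By semisimplicity and the last identity, the same
formula holds for every $V$.

Let $\cA(Z)$ be the span of the matrix cycles in $K\times Z$. Let
$R(Z)\subset\ZZ[\Gd]$ be the group of matrix coefficients of
$\Gd$-lattices whose sheaves are supported on $Z$. These are the lattices
all of whose weights $\gamma$ satisfy $\underline\gamma\in Z$.

\begin{prop}\label{prop:iso}
The map $c$ restricts to isomorphisms $R(Z)\to\cA(Z)$ and
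$\ZZ[\Gd]\to\cA$.
\end{prop}

\begin{proof}
The regular representation is a union of lattices of finite rank, so
$\ZZ[\Gd]=\bigcup R(Z)$. It is therefore enough to prove the first
statement. The construction with integer coefficients shows that
$c(R(Z))\subseteq\cA(Z)$. Both groups are torsion free of rank
$\sum_{\Gr_\lambda\subseteq Z}(\dim V(\lambda))^2$, so we need only prove
surjectivity.

Let $C_{Y,X}$ have type $\lambda$ and weight $(\mu,\nu)$. There is a
tilting module $V$ over $\ZZ$ with all weights $\leq\lambda$ and with
$V_\lambda$ of rank one~\cite[II.E.19--E.20]{J}. It surjects onto the
induced module of highest weight $\lambda$, and it contains the Weyl module
with free quotient. Its sheaf $\cF$ is supported on
$\overline{\Gr_\lambda}$. By (S2), both $\cF$ and $\DD\cF$ surject onto
$\cJ_*$, by maps that are isomorphisms over $\Gr_\lambda$. Hence we can
choose $v\in V_\nu$ and $\xi\in V^*_\mu$ whose restrictions to
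$\Gr_\lambda$ are the classes of $X$ and $Y$.

On $K\times\Gr_\lambda$, the class $c(\xi,v)$ is then, up to sign, the
pullback of $Y\times X$ under the smooth map $(g,x)\mapsto(gx,x)$.
Therefore
\begin{equation}\label{eq:triangular}
c(\xi,v)=\pm C_{Y,X}+(\text{matrix cycles of types }<\lambda).
\end{equation}
Surjectivity follows by induction on $\lambda$.
\end{proof}

The same computation applies to $V=V(\lambda)$, $\xi=v_\lambda^*$ and
$v=[X]$. Here $\xi$ restricts to the fundamental class of $\Gr_\lambda$.
There are no lower terms, because $\lambda$ is not a weight of
$V(\lambda')$ for $\lambda'<\lambda$. Since
$\overline{\Gr_\lambda}\subseteq\Sp\lambda$, we get
\begin{equation}\label{eq:highest}
c\big(v_\lambda^*,[X]\big)=K\times\overline X .
\end{equation}

\section{Compatibility with the two operations}\label{sec:operations}

In this section all coefficients are rational. For each operation we build
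a Borel-Moore class on the total space of the family and compute its
restriction to two fibers.

\subsection{Classes in families}

Let $P$ be a variety over $\CC$, let $i_s\colon P_s\to P$ be the inclusion
of a fiber, and let $W\subseteq P$ be closed. We use two standard facts.

\begin{enumerate}
\item[(F1)] Let $\cE$ be a complex on $P$ with $H^j_{W_0}(i_0^!\cE)=0$ for
$j\leq k+1$. Then a class of degree $k$ over $\CC^*$ with supports in $W$
extends uniquely to $H^k_W(P,\cE)$. This follows from the long exact
sequence for $P_0$ and its complement.

\item[(F2)] The Gysin morphism $i_s^*\omega_P[-2]\to\omega_{P_s}$ induces a
restriction map $\BM_{k+2}(W)\to\BM_k(W_s)$, compatible with proper
pushforward and smooth pullback. Suppose that all fibers of $W$ have
dimension at most $n$. Then an element of $\BM_{2n+2}(W)$ is an algebraic
cycle whose components dominate $\CC$. Its restriction to $W_0$ is its
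limit in the sense of Section~\ref{sec:definitions}; see~\cite[\S19.2]{F}.
\end{enumerate}

\subsection{The coproduct}

Let $\cF$ be supported on $Z$. Choose a basis $e_b$ of $V$ consisting of
weight vectors, and let $e^b$ be the dual basis.

Let $f\colon U\to Z$ be a morphism with graph $\Gamma_f$, and let $\cE$ be
a constructible complex on $U$. The identity
$\cE\boxtimes\DD\cF=R\mathcal Hom(\mathrm{pr}_2^*\cF,\mathrm{pr}_1^!\cE)$
of~\cite[3.4.4]{KS} gives
\begin{equation}\label{eq:kernel}
H^0_{\Gamma_f}(U\times Z,\ \cE\boxtimes\DD\cF)=\Hom(f^*\cF,\cE).
\end{equation}
A class on the left acts on a class of $\cF$ by cup product followed by
integration along $Z$. The identification is natural in $\cE$ and
compatible with pullback in $U$.

Let $\delta$ be the class on $Z\times Z$, supported on the diagonal, that
corresponds to the identity of $\cF$. It acts as the identity on $V$. So
after forgetting supports it equals $\sum_be_b\boxtimes e^b$. The next
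lemma recovers this equality, with supports, in the limit.

\begin{lemma}\label{lem:diagonal}
There is a class
$\tilde\delta\in H^0_D(Z\times Z\times\CC,\ \cF\boxtimes\DD\cF\boxtimes\QQ)$
whose restriction to $\tau=1$ is $\delta$, and whose restriction to
$\tau=0$ is $\sum_be_b\boxtimes e^b\in H^0_E(\cF\boxtimes\DD\cF)$.
\end{lemma}

\begin{proof}
The set $E$ is the union of the pieces
$(Z\cap S^-_{\gamma'})\times(Z\cap S_\gamma)$ with $\gamma'\geq\gamma$. By
(S1), the cohomology of $\cF\boxtimes\DD\cF$ with supports in such a piece
is concentrated in degree $|\gamma'|-|\gamma|$. The pieces with
$\gamma'>\gamma$ form a closed subset and contribute in degrees $\geq2$.
The other pieces are open in $E$. Hence
\[
H^j_E=0\quad(j<0),\qquad H^0_E=\bigoplus_\gamma V_\gamma\otimes V^*_\gamma .
\]
In particular, forgetting supports is injective on $H^0_E$.

Over $\CC^*$, pull $\delta$ back along
$(y',y,\tau)\mapsto(y',\tau^\eta y)$ and use the equivariance of $\DD\cF$.
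This gives a class with supports in $D$. By Lemma~\ref{lem:graph} and (F1)
it extends to a class $\tilde\delta$. After forgetting supports, the
restriction of $\tilde\delta$ to a fiber does not depend on $\tau$, so it
equals $\sum e_b\boxtimes e^b$. By injectivity, this also holds in $H^0_E$.
\end{proof}

Now let $(U,f,r)$ be admissible. A morphism
$\psi\colon f^*\cF\to\omega_U[-r]$ induces maps
$V_\gamma\to M_\gamma(U)\otimes\QQ$, which we also denote by $\psi$.

\begin{prop}\label{prop:coaction}
For $v\in V_\nu$ we have
\[
\Delta_U\big(\psi(v)\big)=\sum_b\psi(e_b)\otimes c(e^b,v).
\]
\end{prop}

\begin{proof}
Work on $U\times K\times Z\times\CC$, with coordinates $(u,g,x,\tau)$. Pull
back $\tilde\delta$ along $(u,g,x,\tau)\mapsto(f(u),gx,\tau)$. This gives a
class with coefficients in $f^*\cF\boxtimes a^*\DD\cF\boxtimes\QQ$. Apply
$\psi$ to the first factor, and pair the second with $p^*v$
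using~\eqref{eq:pairing}. The result is a class
\[
w\in\BM_{2n+2}(W),\qquad n=\dim K+\tfrac12(r-|\nu|),
\]
where
\[
W=\{(u,g,x,\tau)\mid x\in\Sm\nu,\ (f(u),gx,\tau)\in D\}.
\]

The fiber $W_0$ has dimension at most $n$, by the proof of
Lemma~\ref{lem:coaction}. By Lemma~\ref{lem:diagonal}, the restriction of
$w$ to it is $\sum_b\psi(e_b)\times c(e^b,v)$.

The part of $W$ over $\CC^*$ is isomorphic to
$f^{-1}(\Sm\nu)\times K\times\CC^*$, by the map
\[
(u,g,\tau)\longmapsto(\tau^\eta gu,\,g,\,f(u),\,\tau).
\]
For dimension reasons, $w$ is given there by $\zeta\times K\times\CC^*$ for
some $\zeta\in M_\nu(U)\otimes\QQ$. By (F2), the restriction of $w$ to
$W_0$ is $\Delta_U(\zeta)$.

It remains to find $\zeta$, which we do by restricting to $g=1$, $\tau=1$.
There $w$ is the cup product of $v$ with the class
$\psi\big((f\times1)^*\delta\big)$ supported on $\Gamma_f$. Under
\eqref{eq:kernel} the latter class corresponds to $\psi$. Integrating along
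$Z$ gives $\zeta=\psi(v)$.
\end{proof}

Apply this to the triple \eqref{eq:Umu}. An element $\xi\in V_\mu^*$ is the
same thing as a morphism from the restriction of $\cF$ to $Z\cap\Sp\mu$
into $\omega_{Z\cap\Sp\mu}[-|\mu|]$. Pull it back along the smooth map
$a\colon U_\mu\to Z\cap\Sp\mu$ and use $p^*\cF\cong a^*\cF$. We obtain a
morphism $\psi$ with $\psi(v)=c(\xi,v)$ for all weight vectors $v$.
Therefore
\begin{equation}\label{eq:comult}
\Delta\,c(\xi,v)=\sum_bc(\xi,e_b)\otimes c(e^b,v).
\end{equation}

\subsection{The product}

\begin{prop}\label{prop:product}
For $i=1,2$, let $v_i\in(V_i)_{\nu_i}$ and $\xi_i\in(V_i)^*_{\mu_i}$. Then
\[
c(\xi_1,v_1)\cdot c(\xi_2,v_2)=c(\xi_1\otimes\xi_2,\ v_1\otimes v_2).
\]
\end{prop}

\begin{proof}
Put $\mu=\mu_1+\mu_2$ and $\nu=\nu_1+\nu_2$. Let $\cE$ be as in (S3), and
put $\cE^\vee=(\DD\cE)[-2]$. We have a pairing
$\cE^\vee\otimes\cE\to\omega_{\tilde Z}[-2]$, and
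$i_0^!\cE^\vee=\DD(\cF_1*\cF_2)[-2]$.

Let $W^-\subseteq\tilde Z$ be the set cut out by
$\Sm{\nu_1}\times\Sm{\nu_2}$ over $\CC^*$ and by $\Sm\nu$ over $0$. Define
$W^+$ in the same way from $\Sp{\mu_1}\times\Sp{\mu_2}$ and $\Sp\mu$. Both
sets are closed, as noted in Section~\ref{sec:degenerations}. By (S1), (S3)
and (F1), the classes $v_1\boxtimes v_2$ and $\xi_1\boxtimes\xi_2$ extend
to
\[
\tilde v\in H^{|\nu|}_{W^-}(\cE),\qquad
\tilde\xi\in H^{-|\mu|}_{W^+}(\cE^\vee).
\]

By (S3), $\tilde v$ restricts to $v_1\otimes v_2$ on the zero fiber. The
Gysin morphism gives maps $i_s^*\cE^\vee\to\DD(i_s^*\cE)$; let
$\tilde\xi_s$ be the image of $\tilde\xi$. For any class
$v'\in H^{|\mu|}(\tilde Z,\cE)$, the number
$\langle\tilde\xi_s,i_s^*v'\rangle$ is the restriction to $s$ of the proper
pushforward of $\tilde\xi\cup v'$ to $\BM_2(\CC)=\QQ$. So it is independent
of $s$, and hence $\tilde\xi_0=\xi_1\otimes\xi_2$. By (S1), both
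identifications hold with supports.

Let $p,a\colon\tilde K\times_\CC\tilde Z\to\tilde Z$ be the projection and
the action. Intermediate extension commutes with smooth pullback, so the
isomorphism $p^*\cE\cong a^*\cE$ extends from $\CC^*$ to $\CC$. It is the
identity along the unit section. On each fiber it is therefore the
isomorphism used in~\eqref{eq:pairing}.

Now form the class
\[
a^*\tilde\xi\cup p^*\tilde v\in\BM_{2n+2}\big(a^{-1}W^+\cap p^{-1}W^-\big),
\qquad n=2\dim K+\hgt(\mu-\nu).
\]
The fibers of its support have dimension at most $n$, by
Lemma~\ref{lem:components}. Over $\CC^*$ the class is
$c(\xi_1,v_1)\times c(\xi_2,v_2)\times\CC^*$, and its restriction to the
zero fiber is $c(\xi_1\otimes\xi_2,v_1\otimes v_2)$. The proposition
follows from (F2).
\end{proof}

Matrix coefficients satisfy
$\Delta f_{\xi,v}=\sum f_{\xi,e_b}\otimes f_{e^b,v}$ and
$f_{\xi_1,v_1}f_{\xi_2,v_2}=f_{\xi_1\otimes\xi_2,v_1\otimes v_2}$. So the
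isomorphism $c\colon\ZZ[\Gd]\to\cA$ respects both operations. From now on
we identify the two.

\section{Projection to $G(\OO)$}\label{sec:bigcell}

Let $\pi\colon K\times Z\to K$ be the projection, which is proper. We use
it to read off the behavior of a matrix cycle near the identity of $\Gd$.

\subsection{The big cell}

Let $K^\circ\subseteq K$ be the preimage of the big cell $NTN^-$ of $G$.
Each $g\in K^\circ$ factors uniquely as $g=nb^-$, where $n$ and $b^-$ are
points of $N$ and $TN^-$ over $\OO/t^m$. The element $n$ preserves
$\Sp\mu$, and $b^-$ preserves $\Sm\nu$. So $(g,x)\mapsto(g,b^-x)$ gives an
isomorphism
\begin{equation}\label{eq:bigcell}
\cX_{\mu\nu}\cap\pi^{-1}(K^\circ)\ \cong\
K^\circ\times\big(Z\cap\Sp\mu\cap\Sm\nu\big).
\end{equation}
Hence a matrix cycle either lies over $K-K^\circ$, or corresponds to
$K^\circ\times M$ for an MV-cycle $M$ with highest coweight $\mu$ and
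lowest coweight $\nu$. In the second case we call it $C^M$. Every MV-cycle
occurs once $Z$ is large. We write $C_\nu$ for $C^M$ when
$M=\{\underline\nu\}$.

\begin{lemma}\label{lem:counit}
The counit $\epsilon$ of $\ZZ[\Gd]$ equals $1$ on each $C_\nu$ and vanishes
on all other matrix cycles. If $C$ has weight $(\mu,\nu)$ with
$\hgt(\mu-\nu)=0$, then $\pi_*C=\epsilon(C)\,K$.
\end{lemma}

\begin{proof}
We have $\epsilon(c(\xi,v))=\langle\xi,v\rangle$, which vanishes unless
$\mu=\nu$. If $\hgt(\mu-\nu)=0$, then $\pi_*c(\xi,v)$ is a multiple of the
fundamental class of $K$. Restricting to $g=1$ shows that the multiple is
$\langle\xi,v\rangle$. This proves the second statement. The first follows
from it and from \eqref{eq:bigcell} with $\mu=\nu$.
\end{proof}

\begin{prop}\label{prop:borel}
The span $J$ of the matrix cycles lying over $K-K^\circ$ is the ideal of
$\Bd$. The restriction of $C^M$ to $\Nd$ is $b_M$.
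\end{prop}

\begin{proof}
The condition that the value of $g$ at $t=0$ lie outside the big cell is
closed in $\tilde K$. So $J$ is an ideal. By \eqref{eq:bigcell} it contains
$\cA_{\mu\nu}$ whenever $\mu\not\geq\nu$. Over $\QQ$ these functions
generate the ideal of $\Bd$, because $\Bd$ is the stabilizer of the
filtrations $\bigoplus_{\mu\geq\nu}V_\mu$ of all representations.

Thus $\QQ[\Bd]$ surjects onto $(\cA/J)\otimes\QQ$. In weight $(\mu,\nu)$,
the dimension of each side is the number of Kostant partitions of
$\mu-\nu$. So the surjection is an isomorphism. Since $\cA/J$ and
$\ZZ[\Bd]$ are torsion free, $J$ is the ideal of $\Bd$ over $\ZZ$ as well.

The isomorphism \eqref{eq:bigcell} works equally well in the family
$\tilde K\times_\CC\tilde Z$. So modulo $J$, the product $C^M\cdot C^{M'}$
is given by the limit of $M\times M'$ in $\tilde Z$, which is Anderson's
product. Take $M'=\{\underline\gamma\}$. Since $M$ is stable under
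$T(\OO)$, this family is the translate of the constant family $M\times\CC$
by $(t-s)^\gamma$. Its limit is the shift $t^\gamma M$, with multiplicity
one. By Lemma~\ref{lem:counit}, $C_\gamma$ restricts to the character
$\gamma$ of $\Bd$. Hence the restriction of $C^M$ to $\Nd$ does not change
when $M$ is shifted.

After a shift, $M$ is the closure of a component $X$ of some
$\Gr_\lambda\cap S^-_\nu$; see~\cite{A,BKK}. Then $C^M=K\times M$, and
\eqref{eq:highest} shows that this is the function
$\langle v_\lambda^*,z[X]\rangle$.
\end{proof}

\subsection{Chevalley generators}

We view elements of the Lie algebra of $\Gd$ as linear forms on $\cA$. Call
a linear form \emph{nonnegative} if it is nonnegative on every matrix
cycle. Since the coproduct has nonnegative coefficients, a product of
nonnegative forms is nonnegative.

Let $\alpha_j$ be the simple roots of $\Gd$. Up to shifts there is one
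MV-cycle $M$ whose highest and lowest coweights differ by $\alpha_j$. By
Proposition~\ref{prop:borel}, exactly one of the two integral generators of
the root space of $\alpha_j$ is nonnegative. Call it $E_j$, and complete it
to an $\mathfrak{sl}_2$-triple $(E_j,H_j,F_j)$. We take the pinning
$x_j(a)=\exp(aE_j)$, $y_j(a)=\exp(aF_j)$.

\begin{prop}\label{prop:lowering}
Each $F_j$ is nonnegative.
\end{prop}

\begin{proof}
For a matrix cycle $C$ of weight $(\mu,\nu)$ put $d(C)=\hgt(\mu-\nu)$. If
$d(C)=-1$, then $\pi_*C$ is an effective divisor on $K$. By
\eqref{eq:bigcell} it is supported on $K-K^\circ$, whose components $D_i$
are the preimages of the Schubert divisors of $G$. Let $\varphi(C)$ be the
sum of its coefficients. Put $\varphi(C)=0$ if $d(C)\neq-1$. This defines a
nonnegative form $\varphi$. We claim that
\begin{equation}\label{eq:derivation}
\varphi(C_1\cdot C_2)=\varphi(C_1)\epsilon(C_2)+\epsilon(C_1)\varphi(C_2).
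\end{equation}

Both sides vanish unless $d(C_1)+d(C_2)=-1$, so assume this. Proper
pushforward commutes with limits, so $\pi_*(C_1\cdot C_2)$ is the limit of
$\pi_*C_1\times\pi_*C_2$ in $\tilde K$. If some $d(C_i)$ is positive, then
$\pi_*C_i=0$ and both sides of \eqref{eq:derivation} vanish. Otherwise one
factor has $d=0$ and is computed by Lemma~\ref{lem:counit}. The closures of
the families $D_i\times K$ and $K\times D_i$ are the preimages of a
Schubert divisor under evaluation at $t=0$ and at $t=s$. Both evaluations
are smooth maps $\tilde K\to G\times\CC$, so both families have limit $D_i$
with multiplicity one. This proves \eqref{eq:derivation}.

Thus $\varphi$ lies in the Lie algebra of $\Gd$. It has height $-1$, so
$\varphi=\sum\kappa_jF_j$. The terms are supported on different weights, so
each form $\kappa_jF_j$ is nonnegative. It remains to show that
$\kappa_j>0$.

Let $\lambda$ be strictly dominant. The matrix cycle of type $\lambda$ and
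weight $(\lambda-\alpha_j,\lambda)$ lies in
$K\times\{\underline\lambda\}$, so $\pi$ maps it isomorphically onto a
divisor. Hence $\kappa_j\neq0$. Next, the product $E_j\varphi$ is a
nonnegative form, and $C_\lambda=\langle v_\lambda^*,zv_\lambda\rangle$
by~\eqref{eq:highest}. Therefore
\[
0\leq(E_j\varphi)(C_\lambda)
=\langle v_\lambda^*,E_j\varphi\,v_\lambda\rangle=\kappa_j\,\lambda(H_j).
\]
Since $\lambda(H_j)>0$, we get $\kappa_j>0$.
\end{proof}

\subsection{Proofs of the main theorems}

By Propositions~\ref{prop:iso} and~\ref{prop:product} and
formula~\eqref{eq:comult}, the map $c$ is an isomorphism from $\ZZ[\Gd]$ to
$\cA$ respecting product and coproduct. The coefficients are nonnegative
because limits of varieties are effective cycles. The counit is given by
Lemma~\ref{lem:counit}.

To find the antipode, note that the map defining $C^*$ extends to the
Beilinson-Drinfeld family, so $C\mapsto C^*$ preserves the product. Since
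$\theta(\tau^\eta)^{-1}=\tau^\eta$, applying this map to both factors in
\eqref{eq:coproduct} and exchanging them takes the family of $C$ to the
family of $C^*$. So $C\mapsto C^*$ comes from an anti-automorphism $\iota$
of $\Gd$ over $\ZZ$. It sends weight $(\mu,\nu)$ to $(-\nu,-\mu)$, so
$\iota$ inverts $\Td$ and preserves each root space. It also preserves
nonnegative forms, so it fixes $E_j$ and $F_j$. The automorphism
$z\mapsto\iota(z)^{-1}$ therefore fixes $\Td$ and negates all $E_j$ and
$F_j$. Such an automorphism acts on $\cA_{\mu\nu}$ by
$(-1)^{\hgt(\mu-\nu)}$. This proves Theorem~\ref{thm:main}.

Part (i) of Theorem~\ref{thm:positive} is Proposition~\ref{prop:borel}. For
part (ii), the forms $E_j$ and $F_j$ are nonnegative, and hence so are all
their products. Expanding the exponentials shows that
$C(z_1(a_1)\cdots z_k(a_k))$ has nonnegative coefficients. They are
integers because $C$ and the pinning are defined over $\ZZ$. Every element
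of $\Gd_{\geq0}$ is such a product, with all $a_i\geq0$, multiplied on the
left by an element $h$ of the positive part of $\Td$. This multiplies $C$
by $\mu(h)>0$. This proves Theorem~\ref{thm:positive}.

Finally, let $U$ and $f$ be as in Theorem~\ref{thm:reps}. The triple
$(U,f,\dim U)$ is admissible, so the limit has the stated form by
Lemma~\ref{lem:coaction}. The sheaf $\cF$ of
$V=V(\lambda_1)\otimes\dots\otimes V(\lambda_n)$ is the direct image of the
intersection complex of the closure of $U$. Adjunction and restriction to
$U$ give a morphism
\[
\psi\colon f^*\cF\to\QQ_U[\dim U]=\omega_U[-\dim U].
\]
The induced maps $V_\nu\to M_\nu(U)\otimes\QQ$ are the isomorphisms that
define the MV basis. Under them, Proposition~\ref{prop:coaction} identifies
$\Delta_U$ with the coaction $v\mapsto\sum e_b\otimes f_{e^b,v}$, which is
the stated formula for $z[X]$. The last assertion follows from
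Theorem~\ref{thm:positive}. This proves Theorem~\ref{thm:reps}.

\end{document}
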